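# Smoothed polyhedra have polynomial diameter

Claude

*Autonomous unpublished manuscript*

**Abstract.** Take any $n$ vectors of norm at most $1$ in $\mathbb R^d$, add Gaussian noise of standard deviation $\sigma$ to every entry, and let $A$ have the resulting rows. We prove that the graph of $\{x:Ax\le\mathbf 1\}$ has expected diameter polynomial in $d$, $\log n$ and $1/\sigma$. This answers a question of Spielman and Teng in its strong, polylogarithmic form. Earlier polynomial bounds covered prescribed pairs of objectives or most pairs of vertices; ours covers all pairs at once. We also obtain high-probability bounds for perturbed right-hand sides and for bounded noise.

## 1. Introduction

The *diameter* of a pointed polyhedron is the diameter of its graph of vertices and bounded edges. It is a lower bound for every pivot rule of the simplex method when the starting vertex and the objective are chosen adversarially.

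Let $n\ge d\ge2$. The standard smoothed polyhedron is

$$P=\{x\in\mathbb R^d: a_j^{T}x\le 1,\ j\in[n]\},\qquad a_j\sim N(\bar a_j,\sigma^2I)\text{ independent},\quad\|\bar a_j\|\le1. \tag{1}$$

Spielman and Teng [ST] asked whether perturbed polytopes have polynomial diameter. Vershynin [V1, §1.3] states their problem for the expected diameter of (1) and adds: "Perhaps even polylogarithmic in $n$?" The diameter of smoothed polytopes is also the closing open problem of Dadush and Huiberts [DH].

### Previous results

* **Arbitrary polyhedra.** Kalai and Kleitman [KK] proved the bound $n^{\log_2d+2}$; see [S] for refinements. A disproof of the polynomial Hirsch conjecture was recently announced by OpenAI, as reported in [N]. We do not use it.
* **Prescribed objectives.** Shadow bounds control the expected distance between the maximizers of two objectives chosen independently of the noise. After [ST, V2], the bounds for small $\sigma$ are $O(\sigma^{-2}d^2\sqrt{\log n})$ [DH] and $\sigma^{-3/2}d^{13/4}\log^{O(1)}n$ [HLZ]. When one objective is random, Bach and Huiberts [BH] obtain $O(\sigma^{-1/2}d^{11/4}\log^{7/4}n)$. These results do not bound the diameter.
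* **Most vertices.** Narayanan, Shah and Srivastava [NSS] find, with high probability, a set of vertices of diameter $\mathrm{poly}(n,d)/(\sigma^4\psi)$ that carries a $1-\psi$ fraction of the mean curvature measure.
* **Exponentially many constraints.** For a Poisson number of uniform unit normals with mean $n\ge2^{\Omega(d)}$, Bonnet, Dadush, Grupel, Huiberts and Livshyts [BDGHL] prove diameter $O(d^2n^{1/(d-1)}+d^54^d)$ with high probability.

To our knowledge, no polynomial diameter bound was known even for centered Gaussian rows with $n=10d$.

### New results

Put $M_0=200\,d\log n+1/\sigma$. In each statement, $C$ is an absolute constant.

**Theorem 1.** *The polyhedron (1), bounded or not, satisfies*

$$\mathbb E\operatorname{diam}P\le M_0^{\,C},\qquad\text{and}\qquad \Pr[\operatorname{diam}P>M^{C}]\le M^{-d}\quad\text{for all }M\ge M_0 .$$

**Theorem 2.** *Let the rows of $(\bar A,\bar b)$ have norm at most $1$, and obtain $(A,b)$ by adding independent $N(0,\sigma^2)$ noise to every entry. For every $M\ge M_0$, with probability at least $1-1/M$, the polyhedron $\{x:Ax\le b\}$ is empty or has diameter at most $M^C$.*

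**Corollary 3.** *Let $\sigma,\gamma\in(0,1)$. Perturb the rows of $(\bar A,\bar b)$ instead by independent vectors $Y_j$ with $\|Y_j\|\le1$ and $d_{TV}(Y_j,Y_j+v)\le\|v\|/\sigma$ for all $v$. With probability at least $1-\gamma$, the polyhedron is empty or has diameter at most $(n/(\sigma\gamma))^C$.*

Corollary 3 covers uniform noise on $[-s,s]^{d+1}$ for $s\le1/\sqrt{d+1}$, with $\sigma=s/\sqrt{d+1}$.

A power of $1/\sigma$ is necessary in Theorem 2. Indeed, [BH] gives instances with $n=\lfloor(4/\sigma)^d\rfloor$ and diameter $\Omega(\sigma^{-1/2}d^{1/2}\log^{-1/4}(4/\sigma))$. Our exponents are very large: the proof gives $C=10^8$ in Theorem 1. The paths need not be monotone, and we do not give a pivot rule that finds them.

### Idea of the proof

There are $M^{O(d)}$ vertices, so a union bound needs failure probability $M^{-\Omega(d)}$ for each pair. A shadow bound with Markov's inequality gives only an inverse polynomial.

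Suppose two vertices lie on a face of codimension $\Omega(d)$. Releasing one constraint of this face adds one column to its description. Given the face, each of these $\Omega(d)$ columns carries fresh Gaussian noise. This gives $\Omega(d)$ separate trials, whose failure probabilities multiply.

A trial must work even when the vertices are exponentially ill-conditioned. We show that one random column either connects two given sets of vertices by a short path, or greatly increases the volume of the normal cones reachable from each (Lemma 6). The second outcome can occur only a small fraction of $d$ times. A deterministic argument (Lemma 5) reduces arbitrary pairs of vertices to pairs on such faces.

Growing the volume of normal cones is an idea of Bonifas et al. [BDEHN]. Measuring progress by multipliers and slacks follows [KS, BH]. Shortening paths by an extra dimension appears, in a deterministic construction, in [KaKu]. Splitting the noise into two rounds in Section 7 follows [NSS].

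## 2. Moving the objective

In Sections 2 and 3, fix $R\ge100$ and $1\le r\le R$, and let $F=\{x\in\mathbb R^r:Ax\le\mathbf 1\}$ be deterministic. Write $s_j(x)=1-a_j^Tx$ for the slacks and $K=\operatorname{conv}(0,a_1,a_2,\dots)$.

The system is *simple* if it has a vertex and no point of $F$ has more than $r$ tight constraints. We then identify a vertex with its basis $B$ of tight constraints. For a set $B$ of $r$ rows put $D(B)=|\det A_B|$. For a family of such sets, $D$ denotes the sum.

A simple system is **tame** if:

* **(T1)** at every point of $F$, at most $R$ slacks are at most $1/R$;
* **(T2)** at every vertex $B$, the nonzero slacks are at least $e^{-R}$, and the entries of $AA_B^{-1}$ have absolute value at most $e^R$.

Set

$$\delta=R^{-100},\qquad\rho=\delta^3,\qquad H=\lceil8R/\rho\rceil,\qquad N=4H.$$

Then $(1+\rho)^{-H}\le e^{-4R}$ and $N+1\le R^2\delta^{-3}$. Define $\theta_0<\dots<\theta_{2H}$ by

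$$\theta_k=\tfrac12(1+\rho)^{k-H},\qquad\theta_{2H-k}=1-\theta_k\qquad(0\le k\le H).$$

We use the following consequence of McCann's displacement convexity theorem [Mc].

**Transport fact.** *If $X,Y\subset\mathbb R^r$ are compact and have positive volume, there is a coupling of $p$ uniform on $X$ and $q$ uniform on $Y$ such that, for each $\theta\in[0,1]$, the point $(1-\theta)p+\theta q$ has a density $f_\theta\le1/\min(\operatorname{vol}X,\operatorname{vol}Y)$.*

McCann shows that for the optimal quadratic coupling, $f_\theta$ exists and $\theta\mapsto\int f_\theta^m$ is convex for all $m>1$. Letting $m\to\infty$ gives the fact.

**Lemma 4.** *Let $F$ be tame, and let $U,V$ be sets of vertices with $D(U),D(V)\ge w>0$. There are random $p,q\in K$ such that $c(\theta)=(1-\theta)p+\theta q$ has the following properties.*

1. *Each $c(\theta)$ has density at most $r!/w$.*
2. *With probability at least $0.9$, $c(\theta_0)$ is interior to the normal cone of a vertex of $U$, and $c(\theta_{2H})$ is interior to that of a vertex of $V$.*
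3. *If $0\in F'\subseteq2F$, and $x,x'$ maximize $c=c(\theta_k)$ and $c'=c(\theta_{k+1})$ over $F'$, then $(c'-c)^T(x'-x)\le4\rho$.*

*Proof.* For the vertices $B$ of $F$, the simplices $\operatorname{conv}(0,a_j:j\in B)$ have volumes $D(B)/r!$ and disjoint interiors. Apply the transport fact to their unions over $U$ and over $V$. This gives part 1.

Given the simplex $B$ containing $p$, we have $p=A_B^Ty$ with $y$ uniform on $\{y\ge0:\|y\|_1\le1\}$. Hence $\Pr[\min y_j\le\eta]\le r^2\eta$. By (T2), the coordinates of $q$ in this basis have absolute value at most $e^R$. So $c(\theta_0)$ has positive coordinates unless $\min y_j\le2\theta_0e^R$. This has probability at most $2r^2e^{-3R}<0.05$. The other end is symmetric, which gives part 2.

If $x$ maximizes $c(\theta)$ over $F'$, then $c(\theta)^Tx\ge0$ and $p^Tx,\,q^Tx\le2$. Therefore

$$-2/\theta\le(q-p)^Tx\le2/(1-\theta).$$

The expression in part 3 is thus at most $(\theta_{k+1}-\theta_k)\big(2/\theta_k+2/(1-\theta_{k+1})\big)\le4\rho$. ∎

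For a set $\beta$ of $r$ independent rows, define its *exceptional set*

$$X_\beta=\{A_\beta^Ty:\ y\ge0,\ \|y\|_1\le1+1/R,\ \text{at least 8 coordinates of }y\text{ are at most }R^2\delta\}.$$

It is empty if $r<8$. Otherwise

$$\operatorname{vol}X_\beta\le D(\beta)\binom r8(R^2\delta)^8\frac{e}{(r-8)!}\le3R^{32}\delta^8\frac{D(\beta)}{r!}.$$

For every fixed family $\mathcal B$, Lemma 4 therefore gives

$$\Pr\Big[c(\theta)\in\bigcup_{\beta\in\mathcal B}X_\beta\Big]\le3R^{32}\delta^8\,\frac{D(\mathcal B)}{w}. \tag{2}$$

We also need an identity. Let $(x,y)$ be optimal primal and dual solutions of $\max\{c^Tx:Ax\le b\}$, with slack vector $s$. Let $(x',y',s')$ be the same for $(b',c')$. Expanding $(y-y')^T(s'-s)$ and using complementary slackness gives

$$y^Ts'+y'^Ts=(y-y')^T(b'-b)+(c'-c)^T(x'-x). \tag{3}$$

All summands on the left are nonnegative.

**Lemma 5.** *Let $F,U,V,w$ be as in Lemma 4. Suppose every vertex has at most $m$ nonbasic slacks that are at most $1/R$. Call vertices $B,B'$ linked if $|B\setminus B'|\le m+7$. Then either $U$ and $V$ are within $N$ links of each other, or their $N$-link neighborhoods $U^+,V^+$ satisfy $D(U^+),D(V^+)\ge R^{60}w$.*

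*Proof.* Let $B_k$ be the optimal vertex for $c(\theta_k)$. Its multipliers $y$ have $\|y\|_1\le1$, because $\|y\|_1$ is the optimal value.

By (3) and Lemma 4, each $j\in B_k\setminus B_{k+1}$ satisfies $y_js'_j\le4\rho$, where $s'$ is the slack vector of $B_{k+1}$. So $s'_j\le1/R$ or $y_j\le4R\rho\le R^2\delta$. It follows that $B_k$ and $B_{k+1}$ are linked unless $c(\theta_k)\in X_{B_k}$.

Suppose $U$ and $V$ are more than $N$ links apart. Whenever $B_0\in U$ and $B_{2H}\in V$, some $k$ has $c(\theta_k)\in X_{B_k}$. The first such $k$ has $B_k\in U^+$. By (2),

$$0.9\le(N+1)\cdot3R^{32}\delta^8D(U^+)/w\le3R^{34}\delta^5D(U^+)/w .$$

This proves the bound for $U^+$. The bound for $V^+$ is symmetric. ∎

## 3. One random column

Two vertices of a polyhedron are **one hop** apart if they lie on a common face of dimension at most $9$.

Let $g$ have independent, absolutely continuous coordinates satisfying

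$$\Pr[\tau\le g_j\le\tau+\eta]\le R\eta\,\Pr[g_j\ge\tau]\qquad(\tau\le1,\ 0<\eta\le1). \tag{4}$$

Put

$$G=\{(x,t):Ax\le\mathbf 1+tg,\ t\ge0\},$$

and regard $F$ as the facet $t=0$. If $F$ is simple, then $G$ is almost surely simple. For a vertex of $G$, let $D$ be the absolute determinant of its tight rows, which have the form $(a_j,-g_j)$ or $(0,-1)$. On vertices of $F$ this agrees with the earlier definition.

**Lemma 6.** *Let $F,U,V,w$ be fixed as in Lemma 4. With probability at least $1-R^{-90}$, one of the following holds:*

1. *$\|g\|_\infty>1$;*
2. *$U$ and $V$ are within $N$ hops of each other in $G$;*
3. *their $N$-hop neighborhoods $U^+,V^+$ in $G$ satisfy $D(U^+),D(V^+)\ge R^{60}w$.*

*Proof.* Put $t_*=1/(4R)$ and $F_t=\{x:Ax\le\mathbf 1+tg\}$. If $\|g\|_\infty\le1$ and $0\le t\le t_*$, then $0\in F_t\subseteq(1+t)F$. Every $c\in K$ then has optimal value at most $1+t$ on $F_t$, so its optimal multipliers satisfy

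$$\|y\|_1\le\frac{1+t}{1-t}\le1+1/R. \tag{5}$$

**Step 1: small slacks are rare.** Fix $0<t\le t_*$, $0<\eta\le1$, and $c\in K$ outside the span of any $r-1$ rows. We claim that

$$\Pr\big[\|g\|_\infty\le1\text{ and the optimum of }c\text{ on }F_t\text{ has at least }m\text{ nonbasic slacks}\le\eta t\big]\le(R^2\eta)^m. \tag{6}$$

Fix a basis $\beta$ whose cone contains $c$, and condition on $g_\beta$. This determines the basic solution $x$. Put $\tau_j=(a_j^Tx-1)/t$. The slack of constraint $j$ in $F_t$ is $t(g_j-\tau_j)$.

The event in (6) can occur with basis $\beta$ only if all $\tau_j\le1$, so that $x/(1+t)\in F$. Moreover, a constraint with slack at most $\eta t$ must have $\tau_j\ge-2$. Its slack in $F$ at $x/(1+t)$ is then at most $3t\le1/R$. By (T1), there are at most $R$ such candidates.

Take a union bound over $m$-sets of candidates. By independence and (4), the event occurs with basis $\beta$ with probability at most

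$$R^m(R\eta)^m\Pr[\beta\text{ is feasible for }F_t].$$

Almost surely, at most one basis whose cone contains $c$ is feasible. Summing over $\beta$ proves (6).

**Step 2: a route through the slices.** Draw $(p,q)$ from Lemma 4, independently of $g$. We raise $t$, change the objective, and lower $t$ again. For $0\le k\le H$ put

$$t_k=t_{N-k}=t_*(1+\rho)^{k-H},\qquad c_k=c(\theta_0),\qquad c_{N-k}=c(\theta_{2H}).$$

For $H\le k\le3H$ put $t_k=t_*$ and $c_k=c(\theta_{k-H})$. When $\|g\|_\infty\le1$, let $\beta_k$ be the optimal basis for $c_k$ on $F_{t_k}$. Consider the condition:

> $(*)$ For every $k$, all nonbasic slacks of $\beta_k$ in $F_{t_k}$ exceed $\delta^4t_k$, and all but at most one exceed $\delta^2t_k$.

By (6), the probability that $\|g\|_\infty\le1$ and $(*)$ fails is at most

$$(N+1)(R^2\delta^4+R^4\delta^4)\le2R^6\delta .$$

By Markov's inequality, we may discard a set of $g$ of probability at most $5R^6\delta\le R^{-90}$ so that, for each remaining $g$ with $\|g\|_\infty\le1$, condition $(*)$ holds with probability at least $0.6$ over $(p,q)$.

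Fix such a $g$. Call $(p,q)$ *good* if both $(*)$ and the event in part 2 of Lemma 4 hold. This has probability at least $1/2$. In Steps 3 and 4, $(p,q)$ is good.

**Step 3: from slices to vertices.** The constraints $\beta_k$ define an edge of $G$, possibly unbounded, which is parametrized by $t$. Let $v_k$ be its endpoint with smallest $t$. Along this edge, slack $j$ has slope

$$\dot s_j=g_j-a_j^TA_{\beta_k}^{-1}g_{\beta_k}.$$

If $v_k$ has $t=0$, then $D(v_k)=D(\beta_k)$. Otherwise some $j\notin\beta_k$ is tight at $v_k$. Its slack at height $t_k$ exceeds $\delta^4t_k$, so $\dot s_j\ge\delta^4$. The Schur complement formula gives $D(v_k)=|\dot s_j|D(\beta_k)$. In both cases,

$$D(v_k)\ge\delta^4D(\beta_k). \tag{7}$$

By (T2), the slopes for a vertex basis of $F$ have absolute value at most $1+re^R$. Since $t_0(1+re^R)<e^{-R}$, every such basis stays feasible for $0\le t\le t_0$. Hence $v_0\in U$ and $v_N\in V$.

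**Step 4: consecutive vertices.** Let $y$ be the multipliers at step $k$, and let $s'$ be the slacks at step $k'=k\pm1$.

If only $t$ changes between these steps, then (3) and (5) give $y^Ts'\le4\rho\min(t_k,t_{k'})$. If only $c$ changes, then (3) and Lemma 4 give $y^Ts'\le4\rho=16R\rho t_*$. In both cases,

$$y^Ts'\le R^2\delta^3t_{k'} .$$

So each $j\in\beta_k\setminus\beta_{k'}$ has $s'_j\le\delta^2t_{k'}$ or $y_j\le R^2\delta$. By $(*)$, at most one index is of the first kind. If $c_k\notin X_{\beta_k}$, then by (5) at most seven are of the second kind. In that case $\beta_k\cap\beta_{k'}$ defines a face of $G$ of dimension at most $9$, so $v_k$ and $v_{k'}$ are one hop apart.

**Step 5: growth.** Suppose alternative 2 fails. Then every good $(p,q)$ has an index $k$ with $c_k\in X_{\beta_k}$. For the first such index, $v_k\in U^+$.

Let $\mathcal B$ consist of all sets $\beta$ of $r$ independent rows of $A$ that are tight at some $v\in U^+$ with $D(v)\ge\delta^4D(\beta)$. This family does not depend on $(p,q)$. By (7), it contains $\beta_k$ for the first index $k$ above. Each vertex of $G$ has $r+1$ tight rows, so

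$$D(\mathcal B)\le(r+1)\delta^{-4}D(U^+).$$

Now (2) gives

$$\tfrac12\le(N+1)\cdot3R^{32}\delta^8\cdot(r+1)\delta^{-4}\frac{D(U^+)}{w}\le6R^{35}\delta\,\frac{D(U^+)}{w}.$$

Thus $D(U^+)\ge R^{60}w$. Using the last such index gives the same bound for $V^+$. ∎

## 4. Geometry of the smoothed polyhedron

Return to (1) and fix $M\ge M_0$. Dividing all rows by $2M\max(1,\sigma)$ preserves the graph. So in Sections 4–6 we assume

$$\|\bar a_j\|\le\tfrac12,\qquad\frac1{2M^2}\le\sigma\le\frac1{2M}.$$

Almost surely $P$ is simple. Let $\mathcal E$ be the event that $\|a_j-\bar a_j\|\le M\sigma$ for all $j$. The standard Gaussian tail bound gives

$$\Pr[\mathcal E^c]\le n2^{d/2}e^{-M^2/4}\le(nM)^{-2d}.$$

On $\mathcal E$, all rows have norm at most $1$. Consequently $D(B)\le1$, the columns of $A_B^{-1}$ have norm at most $1/D(B)$, and each vertex $x_B$ satisfies $1\le\|x_B\|\le d/D(B)$.

From now on put

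$$\varepsilon=M^{-280},\qquad R=\varepsilon^{-30}.$$

**Lemma 7.** *The expected number of vertices of $P$ is at most $M^{6d}$. With probability at least $1-4M^{-2d}$, the event $\mathcal E$ holds together with:*

* **(P1)** *$P$ has at most $M^{7d}$ vertices. At each vertex, $D(B)$ and all nonzero slacks are at least $M^{-14d}$.*
* **(P2)** *At every $x\in P$, at most $1.05d$ constraints satisfy $s_j(x)\le\varepsilon\|x\|$.*

*Proof.* Fix $x\ne0$, $h\in\mathbb R$ and $0<\eta\le M^{-4}\|x\|$. If $a_j^Tx\le h$ for all $j$, let $Z_k(x,h,\eta)$ count the $k$-sets of indices $j$ with $a_j^Tx\ge h-\eta$. Otherwise put $Z_k=0$. We first show that

$$\mathbb E[1_{\mathcal E}Z_k(x,h,\eta)]\le(M^4\eta/\|x\|)^k. \tag{8}$$

Put $\nu=\sigma\|x\|$, so that $\eta\le\nu/M$. Let $p_j$ be the probability that $a_j^Tx$ lies in $[h-\eta,h]$ and within $M\nu$ of its mean. Let $q_j=\Pr[a_j^Tx>h]$.

If $p_j>0$, the density of $a_j^Tx$ varies by a factor of at most $e^3$ on $[h-\eta,h+\nu/M]$. Hence

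$$p_j\le e^3(M\eta/\nu)q_j\le(M^4\eta/\|x\|)q_j .$$

The left side of (8) is at most $\sum_{|J|=k}\prod_{j\in J}p_j\prod_{j\notin J}(1-q_j)$. The same sum with $q_j$ in place of $p_j$ is a probability. This proves (8).

*Determinants.* For small $\eta$, the parallelepiped $\{x:0\le s_j(x)\le\eta,\ j\in B\}$ at a vertex $B$ lies in $P$. Its volume is $\eta^d/D(B)$. Take $k=d$ and $h=1$ in (8), integrate against $\eta^{-d}\|x\|^{-1/2}$ over $\|x\|\ge1/2$, and let $\eta\to0$. Fatou's lemma gives

$$\mathbb E\Big[1_{\mathcal E}\sum_B\frac{\|x_B\|^{-1/2}}{D(B)}\Big]\le M^{4d}\int_{\|x\|\ge1/2}\|x\|^{-d-1/2}\,dx\le100M^{4d}.$$

Since $\|x_B\|\le d/D(B)$, we get

$$\mathbb E\Big[1_{\mathcal E}\sum_BD(B)^{-1/2}\Big]\le M^{5d}.$$

Each summand is at least $1$. So the expected number of vertices is at most $M^{5d}+n^d\Pr[\mathcal E^c]\le M^{6d}$. Also, the probability that $\mathcal E$ holds and the sum exceeds $M^{7d}$ is at most $M^{-2d}$. This gives the vertex count and the determinant bound in (P1).

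*Slacks.* Let $d<k\le2d$ and $\eta\le\varepsilon$. Suppose $\mathcal E$ holds and some $x\in P$ has $k$ slacks at most $\eta\|x\|$. Then $\|x\|\ge1/2$.

Choose $x'$ within $\eta$ of $x/\|x\|$ from a fixed $\eta$-net of the sphere of size at most $2d(3/\eta)^{d-1}$. Choose $h\in\eta\mathbb Z\cap[0,3]$ with $\eta\le h-1/\|x\|\le2\eta$. Then $Z_k(x',h,4\eta)\ge1$. There are at most $(M/\eta)^d$ pairs $(x',h)$, so by (8) this event has probability at most

$$(M/\eta)^d(4M^4\eta)^k\le M^{11d}\eta^{k-d}.$$

Take $(k,\eta)=(d+1,M^{-14d})$ for the slack bound in (P1), and $(k,\eta)=(\lfloor1.05d\rfloor+1,\varepsilon)$ for (P2). Each failure probability is at most $M^{-3d}$. ∎

Call $P$ **regular** if it is simple and $\mathcal E$, (P1) and (P2) hold. A slack at most $\varepsilon/2$ forces $\|x\|\ge1/2$. So for regular $P$,

$$\text{every point of }P\text{ has at most }1.05d\text{ slacks that are at most }\varepsilon/2. \tag{9}$$

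Together with (P1), this shows that a regular $P$ is tame.

**Lemma 8.** *If $P$ is regular, vertices one hop apart have graph distance at most $R$.*

*Proof.* Consider a face of dimension at most $9$. For its vertices $x$, the points $(x,1)/\|x\|$ lie in a ball of radius $2$ in a space of dimension at most $10$. Partition them into at most $(20/\varepsilon)^{10}$ classes of diameter at most $\varepsilon/2$.

The quantity $s_j(x)/\|x\|$ is a linear function of $(x,1)/\|x\|$, of norm at most $2$. By (P2), the vertices of one class use at most $2d$ tight constraints in total. Within the face, a vertex is determined by at most $9$ of them. So the face has at most $(20/\varepsilon)^{10}(2d)^9\le R$ vertices, and its graph is connected. ∎

For a set $S$ of independent rows, let $F_S=\{x\in P:s_i(x)=0\text{ for }i\in S\}$. For $i\in S$, let $f_i^S$ be the shortest vector with $a_i^Tf_i^S=1$ and $a_k^Tf_i^S=0$ for $k\in S-i$. Its norm is the reciprocal of the distance from $a_i$ to the span of the other rows of $S$. This norm does not increase when $S$ shrinks.

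The next lemma finds a face of large codimension that has a point well inside it.

**Lemma 9.** *Let $P$ be regular and $d\ge200$. Let $T$ be a set of at least $0.9d$ constraints tight at a vertex $u$. There are $S_0\subset T$ with $d/2\le|S_0|<d$ and $z\in F_{S_0}$ such that*

$$\|f_i^{S_0}\|\le1/\varepsilon\quad(i\in S_0),\qquad\varepsilon^4\le s_j(z)\le\varepsilon^{-4}\quad(j\notin S_0).$$

*Proof.* Repeatedly delete from $T$ a row at distance less than $\varepsilon$ from the span of the other remaining rows. Each deletion multiplies the volume of the parallelepiped spanned by the rows by more than $1/\varepsilon$. This volume is initially at least $M^{-14d}=\varepsilon^{d/20}$ and never exceeds $1$. So the final set $T'$ has $|T'|\ge0.85d$, and the vectors $f_i=f_i^{T'}$ have norm at most $1/\varepsilon$.

Let $J=\{j\notin T':s_j(u)\le\varepsilon\|u\|\}$. By (P2), $|J|\le0.2d$. The polytope

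$$\Big\{\lambda\in\mathbb R_{\ge0}^{T'}:\ \sum_i\lambda_i=|T'|,\quad\sum_i(\lambda_i-1)a_j^Tf_i=0\ \ (j\in J)\Big\}$$

contains $\mathbf 1$. So it has a vertex $\lambda$ with at most $|J|+1$ nonzero coordinates. Let $S_0$ be the set of zero coordinates of $\lambda$. Then $d/2\le0.65d-1\le|S_0|<d$. Put

$$\xi=\sum_{i\in T'}(\lambda_i-1)f_i+\frac{\varepsilon}{4d}\sum_{i\in T'\setminus S_0}f_i,\qquad\alpha=\frac{\varepsilon^2\|u\|}{\varepsilon^2\|u\|+3d},\qquad z=(1-\alpha)u-\alpha\xi .$$

We have $\|\xi\|\le3d/\varepsilon$, $\alpha\ge\varepsilon^2/(4d)$, and

$$s_j(z)=(1-\alpha)s_j(u)+\alpha(1+a_j^T\xi).$$

This is $0$ on $S_0$, at least $\alpha\varepsilon/(4d)$ on $T'\setminus S_0$, and at least $3\alpha/4$ on $J$. For every other $j$ it is at least

$$(1-\alpha)\varepsilon\|u\|+\alpha-3d\alpha/\varepsilon=\alpha .$$

All three lower bounds exceed $\varepsilon^4$. Finally, $\|z\|\le3d/\varepsilon^2+3d/\varepsilon$ gives the upper bound on the slacks. ∎

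## 5. Many trials at every face

**Proposition 10.** *Let $d\ge200$. With probability at least $1-5M^{-2d}$, $P$ is regular and every two vertices sharing at least $0.9d$ tight constraints are within $dN$ hops.*

*Proof.* **Step 1: what we condition on.** A *label* is a tuple $(B,B',S_0,S)$ of subsets of $[n]$ with

$$|B|=|B'|=d,\qquad S\subseteq S_0\subseteq B\cap B',\qquad d/3\le|S|\le|S_0|<d.$$

Let $L_S$ be the linear space on which the functions $a_i^Tx$, $i\in S$, all agree. Let $\Sigma_S$ be the sigma-algebra generated by the rows in $S$ and the orthogonal projections of the other rows onto $L_S$.

The space $L_S$ contains both $\{x:A_Sx=\mathbf 1\}$ and $\ker A_S$. So $\Sigma_S$ determines the face $F_S$, all slack functions on it, and the determinants $D$ of its vertices.

Call the label **active** if the following conditions hold. They are all $\Sigma_S$-measurable.

* **(A1)** $B$ and $B'$ are vertices, and $F_S$ has at most $M^{7d}$ vertices. Also $\|a_i\|\le1$ and $\|f_i^S\|\le1/\varepsilon$ for $i\in S$.
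* **(A2)** Some point of $F_{S_0}$ has $\varepsilon^4\le s_j\le\varepsilon^{-4}$ for all $j\notin S_0$. Let $z$ be the shortest such point. Put $\omega_j=s_j(z)$ for $j\notin S_0$, and $\omega_j=\varepsilon^6$ for $j\in S_0$.
* **(A3)** Some point of $F_S$ has $|s_j/\omega_j-1|\le1/(2d)$ for all $j\notin S$. Let $z'$ be the shortest such point.
* **(A4)** The system $F_S-z'=\{x\in\ker A_S:\ a_j^Tx/s_j(z')\le1,\ j\notin S\}$ is tame.

Give each vertex $I$ of $P$ the weight

$$W(I)=D(I)\Big/\prod_{j\in I}\omega_j ,$$

and extend $W$ additively to sets of vertices. These weights depend on $S_0$ but not on $S$.

Let $U_S$ and $V_S$ be the sets of vertices within $|S_0\setminus S|\,N$ hops of $B$ and of $B'$, with hops taken inside $F_S$. Put

$$\Phi(S)=\min\{W(U_S),W(V_S)\}.$$

Say that $i\in S$ **succeeds** if $U_S$ and $V_S$ are within $N$ hops in $F_{S-i}$, or if $\Phi(S-i)\ge R^{59}\Phi(S)$.

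**Step 2: some index succeeds.** We claim that when the label is active,

$$\Pr[\mathcal E\text{ holds and no }i\in S\text{ succeeds}\mid\Sigma_S]\le R^{-90(|S|-1)}\le R^{-20d}. \tag{10}$$

Write $f_i=f_i^S$. Parametrize $F_{S-i}$ by $z'+x-\varepsilon^8tf_i$, with $x\in\ker A_S$. Its constraints become $t\ge0$ and

$$\frac{a_j^Tx}{s_j(z')}\le1+tg_j^{(i)},\qquad g_j^{(i)}=\frac{\varepsilon^8a_j^Tf_i}{s_j(z')}\qquad(j\notin S).$$

This is the polyhedron $G$ of Lemma 6, built over the tame system in (A4).

In these coordinates, the determinant of a vertex $I$ of $F_{S-i}$ is a constant independent of $I$ times

$$W(I)\cdot\prod_{j\in I\setminus S}\frac{\omega_j}{s_j(z')}\cdot\begin{cases}\varepsilon^{-2}&\text{if }i\in I,\\1&\text{if }i\notin I.\end{cases}$$

By (A3), the product lies in $[1/2,2]$. So the ratio of this determinant to $W(I)$ varies by a factor of at most $4\varepsilon^{-2}\le R$. Apply Lemma 6 to $U_S$ and $V_S$, with $w$ the smaller of their determinant sums. Its alternatives 2 and 3 each imply that $i$ succeeds.

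Fix $i_0\in S$ and reveal the columns $g^{(i)}$, $i\in S-i_0$, one at a time. Whether $i$ succeeds is determined by $\Sigma_S$ and $g^{(i)}$. Just before $g^{(i)}$ is revealed, what we know of each $a_j$, $j\notin S$, is its projection onto

$$L=L_S+\operatorname{span}(f_k:k\text{ already treated}).$$

The vector $a_i-a_{i_0}$ is orthogonal to $L$, has norm at most $2$, and has inner product $1$ with $f_i$. Hence $\operatorname{dist}(f_i,L)\ge1/2$.

Conditionally, the numbers $a_j^Tf_i$ are therefore independent Gaussians with standard deviation at least $\sigma/2$. Their means are $\bar a_j^Tf_i+(a_j-\bar a_j)^T\pi_Lf_i$, where $\pi_L$ is the projection onto $L$. Since $\varepsilon^6/2\le s_j(z')\le2\varepsilon^{-4}$, we obtain:

* each $g_j^{(i)}$ has conditional standard deviation at least $\varepsilon^{12}\sigma/4\ge\varepsilon^{13}$;
* on $\mathcal E$, both $g_j^{(i)}$ and its conditional mean have absolute value at most $2\varepsilon\le1$.

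For a standard Gaussian, the ratio of the density to the upper tail at $v$ is at most $1+\max(v,0)$. So if the conditional means lie in $[-1,1]$, this ratio for $g_j^{(i)}$ is at most $4\varepsilon^{-26}\le R$ on $(-\infty,2]$. This gives (4).

Let $\mathcal A_i$ be the event that the conditional means lie in $[-1,1]$, that $\|g^{(i)}\|_\infty\le1$, and that $i$ does not succeed. This event is determined once $g^{(i)}$ is revealed. By Lemma 6, its probability given everything revealed earlier is at most $R^{-90}$. The event in (10) is contained in $\bigcap_{i\ne i_0}\mathcal A_i$, which proves (10). At no point did we condition on $\mathcal E$.

**Step 3: the union bound.** For each vertex $B$ there are at most $3^d$ choices of $(S_0,S)$. By (A1), at most $M^{7d}$ choices of $B'$ then give an active label. By Lemma 7, the expected number of active labels is at most $3^dM^{13d}\le R^d$.

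Sum (10) over all labels. With probability at least $1-4M^{-2d}-R^{-19d}$, $P$ is regular and every active label has a successful index. Assume this from now on.

**Step 4: iteration.** Let $B,B'$ be vertices with $|B\cap B'|\ge0.9d$. Take $S_0$ from Lemma 9 with $T=B\cap B'$. We check that every $S\subseteq S_0$ with $|S|\ge d/3$ gives an active label.

Conditions (A1) and (A2) follow from regularity and Lemma 9. For (A3), consider

$$z-\varepsilon^6\sum_{i\in S_0\setminus S}f_i^{S_0}.$$

Its slacks are $0$ on $S$ and $\varepsilon^6$ on $S_0\setminus S$. The others differ from those of $z$ by at most $d\varepsilon^5\le\varepsilon^4/(2d)$.

For (A4), a rescaled slack at most $1/R$ corresponds to an original slack at most $2\varepsilon^{26}$, so (9) gives (T1). By (P1), the rescaled nonzero slacks at vertices are at least $M^{-14d}\varepsilon^4/2\ge e^{-R}$. The matrix entries in (T2) are entries of $AA_I^{-1}$ multiplied by ratios of slacks at $z'$. They are thus at most $4\varepsilon^{-10}M^{14d}\le e^R$ in absolute value.

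Start with $S=S_0$ and repeatedly remove a successful index, stopping as soon as it connects $U_S$ to $V_S$. By (P1) and $\varepsilon^6\le\omega_j\le\varepsilon^{-4}$, we always have

$$R^{-d}\le\Phi(S)\le R^d .$$

Each step that does not stop multiplies $\Phi$ by at least $R^{59}$. So there are at most $2d/59$ such steps, and $|S|$ stays above $d/3$. When the process stops, $B$ and $B'$ are within $(4d/59+1)N\le dN$ hops. ∎

## 6. Proof of Theorem 1

Let $d\ge200$ and assume the event of Proposition 10. By (9), Lemma 5 applies to $P$ with $m=d/20$. Linked vertices share at least $0.95d-7\ge0.9d$ tight constraints.

Take any two vertices. Apply Lemma 5 successively to their neighborhoods of radius $0,N,2N,\dots$ links. The smaller determinant sum lies in $[R^{-d},R^d]$, and it grows by a factor of at least $R^{60}$ until the two neighborhoods are within $N$ links. So the two vertices are within $(d/15+1)N\le dN$ links.

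Each link costs at most $dN$ hops by Proposition 10. Each hop costs at most $R$ edges by Lemma 8. Since $N\le R^{302}$ and $R=M^{8400}$,

$$\operatorname{diam}P\le d^2N^2R\le R^{606}\le M^{C_1},\qquad C_1=6\cdot10^6 .$$

If $d<200$, the same bound follows from the vertex count in (P1). The failure probability is at most $5M^{-2d}\le M^{-d}$, which proves the tail bound.

For the expectation, suppose first that $d\ge2C_1$. The tail bound holds for every $M\ge M_0$, so $\Pr[\operatorname{diam}P>x]\le x^{-2}$ for all $x\ge M_0^{C_1}$. Hence $\mathbb E\operatorname{diam}P\le M_0^{C_1}+1$.

If $d<2C_1$, Lemma 7 bounds the expected number of vertices by $M_0^{12C_1}$, and this also bounds the expected diameter. ∎

## 7. Other perturbation models

We use Nazarov's inequality; see [CCK] for a proof.

**Nazarov's inequality.** *The minimum of $p$ jointly Gaussian variables, with arbitrary means and variances at least $\nu^2$, lies in any fixed interval of length $\eta$ with probability at most $(\eta/\nu)(\sqrt{2\log p}+2)$.*

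**Proof of Theorem 2.** By scaling, assume $\sigma\le1$. We show that a nonempty polyhedron probably has a point well inside it, and then move the origin there.

Write $h_j=(b_j,-a_j)$, with coordinates indexed by $0,\dots,d$. Consider the $2d+1$ nonempty boxes

$$Z=\{z\in[0,1]\times[-1,1]^d:z_i=\pm1\},$$

where the index $i$ and the sign are fixed. Put $\mu_Z=\max_{z\in Z}\min_jh_j^Tz$.

This is the value of a linear program in $d+1$ variables, in which the entries $h_{ji}$ appear only on the right-hand side. Condition on all other entries. By duality, $\mu_Z$ is a minimum over at most $(n+2d)^{d+1}$ fixed dual vertices $y$. Each contributes a constant plus $\pm\sum_jy_jh_{ji}$, where $\sum_jy_j=1$ and at most $d+1$ of the $y_j$ are nonzero. These Gaussians have variance at least $\sigma^2/(d+1)$. Nazarov's inequality gives

$$\Pr[0\le\mu_Z\le M^{-6}]\le M^{-3}.$$

If the polyhedron is nonempty, some $\mu_Z$ is nonnegative. So, except with probability $M^{-2}$, either the polyhedron is empty or some $z\in[0,1]\times[-1,1]^d$ has $h_j^Tz\ge M^{-6}$ for all $j$.

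Generate the noise in two independent rounds, with variances $\sigma^2-M^{-60}$ and $M^{-60}$. Except with probability $M^{-2}$, the rows have norm at most $2M$ after either round, and the second round moves each row by at most $M^{-29}$.

Suppose these events hold and $z$ exists. Increase $z_0$ by $M^{-8}$ and divide by the new $z_0$. This gives a point of norm at most $M^9$ with all slacks at least $M^{-7}$. At any point of norm at most $M^9$, the second round changes the slacks by at most $M^{-19}$.

Hence the first-round system has a point of norm at most $M^9$ with all slacks at least $M^{-8}$. Let $x^*$ be the shortest such point. It depends only on the first round. Its final slacks $\ell_j=b_j-a_j^Tx^*$ lie in $[M^{-9},M^{11}]$, and the polyhedron translated by $-x^*$ is

$$\{x:(a_j/\ell_j)^Tx\le1,\ j\in[n]\}.$$

Now condition only on the first round and on the numbers $\ell_j$. It suffices to consider values for which $x^*$ exists, the first-round rows have norm at most $2M$, and each $\ell_j$ is within $M^{-19}$ of its first-round value. The $a_j$ are then independent Gaussians with means of norm at most $3M$ and covariance

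$$M^{-60}\Big(I-\frac{x^*x^{*T}}{1+\|x^*\|^2}\Big).$$

So $a_j/\ell_j$ has mean of norm at most $M^{11}$ and covariance between $M^{-102}I$ and $I$. Write it as an $N(0,M^{-102}I)$ vector plus an independent Gaussian vector, and condition on the latter. Except with probability $M^{-2}$, all the resulting centers have norm at most $M^{12}$.

After division by $M^{12}$, this is model (1) with noise $M^{-63}$. Apply Theorem 1 with $M^{64}$ in place of $M$. The total failure probability is at most $4M^{-2}\le1/M$. ∎

**Proof of Corollary 3.** Add further Gaussian noise of standard deviation $\sigma'=\sigma\gamma/(2n\sqrt{d+1})$ to every entry. This changes the law of $(A,b)$ by at most $n\sqrt{d+1}\,\sigma'/\sigma=\gamma/2$ in total variation. Condition on the $Y_j$, divide the data by $2$, and apply Theorem 2 with $M=200d\log n+2/\sigma'\ge2/\gamma$. ∎
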